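\documentclass[11pt,oneside]{amsart}
\usepackage[centering]{geometry}
\usepackage{amssymb,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand\Kl{\mathrm{Kl}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\ord{\operatorname{ord}}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\OO{\mathcal{O}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fp{\mathfrak{p}}
\newcommand\ba{\bm{\alpha}}
\newcommand\bw{\bm{w}}
\newcommand\one{\mathbf{1}}

\title[Horizontal distribution of Kloosterman paths]{Horizontal distribution of Kloosterman paths\\ to prime power moduli}
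\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Kloosterman sums and paths modulo $p^n$ when both parameters and the exponent $n\geqslant 2$ are fixed, so that only the prime $p$ varies. We determine the joint horizontal Sato--Tate law of any finite collection of these sums. The centered paths converge in law, in every $L^\gamma$ with $\gamma<\infty$, to a random Fourier series with dependent coefficients. For $n\geqslant 3$, the rearranged paths of Mili\'cevi\'c and Zhang converge in law in the uniform topology. The arithmetic input is that the $p$-adic digits of the square roots of distinct squarefree integers $d\ne1$ are jointly equidistributed as $p$ varies. We prove it by covering almost all points of a box with lines along which the summand is essentially periodic with a friable period.
\end{abstract}

\maketitle

\section{Introduction}

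The limit theorems for Kloosterman paths of Kowalski--Sawin~\cite{KS}, Ricotta, Royer and Shparlinski~\cite{RR,RRS}, and Mili\'cevi\'c--Zhang~\cite{MZ} are \emph{vertical}: their randomness comes from averaging over the parameters of the sum. Behind them lies a \emph{horizontal} question. What does one see if the parameters are fixed integers and only the prime moves? For prime moduli, already the law of the endpoint is the subject of Katz's open conjecture~\cite{Katz}; see \cite{FM,Xi} for progress with composite moduli. In this paper we treat the horizontal question modulo $p^n$ for every $n\geqslant2$.

\subsection{Kloosterman paths}
Fix integers $a$, $b\neq0$ and $n\geqslant2$. For a prime $p\nmid 2b$, let
\[ \Kl_{p^n}(a,b)=\frac1{p^{n/2}}\sum_{1\leqslant x\leqslant p^n,\ p\nmid x}e\Big(\frac{ax+b\bar x}{p^n}\Big). \]
Join its successive partial sums by segments, and spend equal time on each segment. This gives the Kloosterman path $t\mapsto\Kl_{p^n}(t;(a,b))$ on $[0,1]$. We record its shape by the centered path
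\[ \Kl^{\mathrm c}_{p^n}(t)=\Kl_{p^n}(t;(a,b))-\int_0^1\Kl_{p^n}(u;(a,b))\,\mathrm du. \]
All of these become random variables when $p$ is drawn uniformly from the primes up to $X$ not dividing $2b$. Convergence in law refers to $X\to\infty$.

\subsection{Main result}
Choose $\sqrt d\in\overline\Q$ for each squarefree integer $d$, with $\sqrt1=1$. For $h\neq a$, write
\[ (a-h)b=m_h^2d_h,\qquad \nu_h=m_h\sqrt{d_h}\qquad(m_h\geqslant1,\ d_h\text{ squarefree}). \]
Let $\Phi$ be a Haar-distributed element of $\Gal(\overline\Q/\Q)$. For $x\neq0$ fixed by $\Phi$, put $[x]=\Phi(\sqrt x)/\sqrt x\in\{\pm1\}$. Put $\varepsilon=i$ if $n$ is odd and $[-1]=-1$, and $\varepsilon=1$ otherwise. Let $\theta_d$, for squarefree $d\ne1$, be uniform on $\R/\Z$ and independent of each other and of $\Phi$, and let $\theta_1=0$. Finally, set
\begin{equation}\label{Vh}
V_h=\begin{cases}2[\nu_h]^n\operatorname{Re}\big(\varepsilon\, e(m_h\theta_{d_h})\big)&\text{if $h\ne a$ and $[d_h]=1$},\\ 0&\text{otherwise}.\end{cases}
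\end{equation}

\begin{proposition}\label{series}
Almost surely, the symmetric partial sums of
\[ \mathrm K(t)=\Big(t-\frac12\Big)V_0+\sum_{h\neq0}\frac{e(ht)}{2\pi ih}V_h \]
converge uniformly on $[0,1]$. In particular, $\mathrm K$ is almost surely continuous.
\end{proposition}

\begin{theorem}\label{main}
Fix integers $a$, $b\ne0$ and $n\geqslant2$, and let the prime $p$ vary.
\begin{enumerate}
\item For every $H$, the vector $(\Kl_{p^n}(a-h,b))_{|h|\leqslant H}$ converges in law to $(V_h)_{|h|\leqslant H}$.
\item For every $1\leqslant\gamma<\infty$, the path $\Kl^{\mathrm c}_{p^n}$ converges in law to $\mathrm K$ in $L^\gamma([0,1])$.
\end{enumerate}
\end{theorem}

Let $\mu$ be the measure $\mathrm dx/(\pi\sqrt{4-x^2})$ on $[-2,2]$. The first assertion contains the following horizontal Sato--Tate law.

\begin{corollary}
Let $c_1,\dots,c_m$ be nonzero integers no nonempty subproduct of which is a square, and let $n\geqslant2$. As $p$ varies, $(\Kl_{p^n}(c_i,1))_{i\leqslant m}$ is equidistributed with respect to $(\frac12\delta_0+\frac12\mu)^{\otimes m}$.
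\end{corollary}

\begin{remark}
The vertical limits in \cite{KS,RR,MZ} have independent coefficients. In $\mathrm K$, a single angle drives all frequencies in a square class, and the vanishing of the coefficients follows a multiplicative pattern. The path also acquires a mean. For $a=0$, $b=-1$ and even $n$, this mean is Riemann's function $\E\,\mathrm K(t)=\sum_{m\geqslant1}e(m^2t)/(\pi im^2)$.
\end{remark}

\begin{remark}
We prove nothing about Kloosterman sums to prime moduli, and we obtain no rate of convergence. Nor can we remove the centering or take $\gamma=\infty$ in Theorem~\ref{main}. Either step would need control of sums of $\Kl_{p^n}(a-h,b)$ over ranges of $h$ that grow like a power of $p$. This difficulty disappears for the paths of \S\ref{rearr}.
\end{remark}

\subsection{Square roots and their digits}
Call $K\neq\Q$ \emph{multiquadratic} if it is generated by finitely many square roots of integers. A prime ideal $\fp$ above a completely split prime $p$ gives an embedding $K\subset\Q_p$. We write $\{\xi\}_\fp$ for the image of $\xi\in K$ in $\Q_p/\Z_p\subset\R/\Z$. The arithmetic content of the paper is the next theorem.

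\begin{theorem}\label{arith}
Let $K$ be multiquadratic, let $\chi$ be a Hecke character of $K$ of finite order, let $n\geqslant1$, and let $\eta_1,\dots,\eta_n\in K$ with $\eta_n\notin\Q$. Then
\[ \sum_{\substack{N\fp=p\leqslant X\\ p\text{ split}}}\chi(\fp)\,e\Big(\Big\{\frac{\eta_1}p+\dots+\frac{\eta_n}{p^n}\Big\}_\fp\Big)=o\Big(\frac X{\log X}\Big). \]
\end{theorem}

For $K$ quadratic, $n=1$ and $\chi=1$, this is the equidistribution theorem of Duke--Friedlander--Iwaniec~\cite{DFI} and T\'oth~\cite{Toth}. We know of no published case with $n\geqslant2$ or with $\eta_n$ of degree greater than two. In higher degree, the results of Hooley~\cite{Hooley} and Kowalski--Soundararajan~\cite{KSo} rely on moduli with several prime factors. The bounds for sums of products in \cite{MZ,MRS} average over the argument of the square root.

Our proof starts from reciprocity. Extend the summand to ideals, and follow it along a line of generators $\alpha+tw$. It then becomes a rational phase in $t$, whose modulus is a power of a discriminant $\Delta(\alpha,w)$. This modulus is far too large for completion. But if $\Delta$ has only small prime factors, differencing removes all of them except one, and the sum cancels. We therefore keep only the lines with friable $\Delta$, and we show that they cover almost every point evenly. The same argument applies with four generators moving at once, and this gives bilinear estimates in all ranges.

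Choosing a factorable modulus in order to use the $q$-analogue of van der Corput's method is an idea from Heath-Brown's work on $X^3+2$ \cite{HB}, where a positive proportion of the ideals is enough. Our covering statement rests on theorems of Sun~\cite{Sun} and Tao--Ziegler~\cite{TZ}; concatenation was used for bilinear sums in number fields by Green and Sawhney~\cite{GS}. We insert sieve weights in the manner of Green and Tao~\cite{GT1}.

\subsection{Rearrangement}\label{rearr}
Mili\'cevi\'c and Zhang also consider the path $\Kl^\circ_{p^n}(t;(a,b))$ formed in the same way from the partial sums of
\[ \frac1{p^{n/2}}\sum_{1\leqslant x\leqslant p^{n-1},\ p\nmid x}f(x),\qquad f(x)=\sum_{\substack{y\bmod p^n\\ y\equiv x\bmod p^{n-1}}}e\Big(\frac{ay+b\bar y}{p^n}\Big). \]
Put $\beta(h;t)=\int_0^te(hu)\,\mathrm du$. They prove that its vertical limit as $n\to\infty$ is $\Kl^\circ(t)=\sum_h\beta(h;t)U_h$, with independent $U_h$ of law $\mu$ \cite[Theorem 2]{MZ}. For these paths we obtain a horizontal theorem in the uniform topology.

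\begin{theorem}\label{rearranged}
Fix $n\geqslant3$ and integers $a,b$ such that $ab$ is not a square. Let $p$ vary over the primes with $(ab/p)=1$. Then $\Kl^\circ_{p^n}(\cdot;(a,b))$ converges in law in $C^0([0,1],\C)$ to
\[ \mathrm K^\circ_n(t)=\sum_{h\in\Z}2\beta(h;t)\cos 2\pi\big(\vartheta_0+\vartheta_1h+\dots+\vartheta_{n-1}h^{n-1}\big), \]
where the $\vartheta_j$ are independent and uniform on $\R/\Z$. As $n\to\infty$, $\mathrm K^\circ_n$ converges in law to $\Kl^\circ$.
\end{theorem}

Section~\ref{core} reduces Theorem~\ref{arith} to two propositions on lines, which are proved in Sections~\ref{expsums} and~\ref{friable}. Section~\ref{law} treats the paths.

\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance to $\Z$, and $\E$ for expectations and finite averages. The letters $p$ and $\ell$ denote primes, $N$ is the norm, and $\rho$ is Dickman's function. Implied constants may depend on all fixed data, but not on the sieve parameter $s$ unless this is indicated. The terms $o(1)$ refer to $X\to\infty$ with $s$ fixed, and they are uniform in the box sizes $H_i$.

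\section{Preliminaries}

\subsection{Uniformity norms}
Let $\mathcal C$ denote complex conjugation. Suppose that $x=(x_1,\dots,x_d)$ ranges over a product of finite sets, and that $|G_m|\leqslant1$ and $G_m$ does not depend on $x_m$. Repeated use of Cauchy--Schwarz gives
\begin{equation}\label{CS}
\Big|\E_xF(x)\prod_{m\leqslant d}G_m(x)\Big|^{2^d}\leqslant\E_{x^0,x^1}\prod_{\epsilon\in\{0,1\}^d}\mathcal C^{|\epsilon|}F(x_1^{\epsilon_1},\dots,x_d^{\epsilon_d}).
\end{equation}

A \emph{progression} of rank $j$ in a finite abelian group $Z$ is a multiset $Q=\{\sum_{i\leqslant j}n_iv_i:|n_i|\leqslant N_i\}$. Replacing each $N_i$ by $\epsilon N_i$ gives $\epsilon Q$. For $f:Z\to\C$, put
\[ \|f\|_{Q_1,\dots,Q_d}^{2^d}=\E_{x\in Z}\E_{h_m^0,h_m^1\in Q_m}\prod_{\epsilon\in\{0,1\}^d}\mathcal C^{|\epsilon|}f(x+h_1^{\epsilon_1}+\dots+h_d^{\epsilon_d}). \]
Taking every $Q_m$ equal to $Z$ gives the Gowers norm $\|f\|_{U^d(Z)}$.

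\begin{proposition}[{Tao--Ziegler \cite[Theorem 1.24]{TZ}}]\label{concat}
For all $d,j$ and $\epsilon_0>0$ there is $\epsilon\in(0,1)$ with the following property. Let $Q_{i,m}$ be progressions of rank at most $j$, where $i$ runs over a finite set and $m\leqslant d$. If $|f|\leqslant1$ and $\E_i\|f\|_{Q_{i,1},\dots,Q_{i,d}}\geqslant\epsilon_0$, then
\[ \E_{i,i'}\|f\|_{(\epsilon Q_{i,m}+\epsilon Q_{i',m'})_{m,m'\leqslant d}}\geqslant\epsilon. \]
\end{proposition}

The next result extends a theorem of Frantzikinakis and Host~\cite{FH} to number fields.

\begin{proposition}[{Sun \cite[Theorem 1.10]{Sun}}]\label{sun}
Let $F$ be a number field of degree $r_F$, and identify $\OO_F$ with $\Z^{r_F}$ by an integral basis $(b_i)$. For $d\geqslant2$ and $\epsilon>0$ there are positive integers $Q,R$ such that the following holds for all large $M$. Let $\widetilde M$ be the least prime above $4M$, and let $f$ be multiplicative on $\OO_F$ with $|f|\leqslant1$. Then on $(\Z/\widetilde M\Z)^{r_F}$ one can write $f\one_{[1,M]^{r_F}}=f_{\mathrm s}+f_{\mathrm u}$, where
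\[ |f_{\mathrm s}|\leqslant1,\qquad|f_{\mathrm s}(x+Qb_i)-f_{\mathrm s}(x)|\leqslant R/M\quad\text{for all }x,i,\qquad\|f_{\mathrm u}\|_{U^d}\leqslant\epsilon. \]
\end{proposition}

\subsection{Square roots modulo $p^n$}
We use Sali\'e's evaluation; see \cite[(12.39)]{IK} or \cite[Lemma 2]{MZ}.

\begin{lemma}\label{salie}
Let $n\geqslant2$ and $p\nmid2b$. Then $\Kl_{p^n}(a,b)=0$ unless $ab=\nu^2$ with $\nu\in\Z_p^\times$. In that case
\[ \Kl_{p^n}(a,b)=2\Big(\frac\nu p\Big)^n\operatorname{Re}\big(\varepsilon_{p^n}e(2\nu/p^n)\big), \]
where $\varepsilon_{p^n}=i$ if $p^n\equiv3\bmod4$ and $\varepsilon_{p^n}=1$ otherwise.
\end{lemma}

For any place $v\mid\ell$ of a number field $K$, let $\{\xi\}_v$ be the image of $\Tr_{K_v/\Q_\ell}\xi$ in $\Q_\ell/\Z_\ell$. It vanishes if $\xi$ is $v$-integral. Partial fractions in $\Q$ give the reciprocity law
\begin{equation}\label{recip}
\sum_{v\text{ finite}}\{\xi\}_v\equiv\Tr_{K/\Q}\xi\pmod1\qquad(\xi\in K).
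\end{equation}

\subsection{Weyl's inequality and the sieve}
We need Weyl's inequality in its inverse form; see \cite[\S4]{GT2} for one variable and \cite{Tao} for several.

\begin{lemma}\label{weyl}
Let $P$ be a real polynomial, and let $I_i\subseteq[-N_i,N_i]$ be intervals. Suppose that $|\sum_{x\in\prod I_i}e(P(x))|\geqslant\lambda\prod N_i$, where $0<\lambda<1$. Then either $\min N_i\ll\lambda^{-C}$, or there is $1\leqslant q\ll\lambda^{-C}$ such that
\[ \|q\vartheta\|\ll\lambda^{-C}\prod N_i^{-j_i} \]
for every nonconstant term $\vartheta\prod x_i^{j_i}$ of $P$. The constants depend only on the degree and the number of variables.
\end{lemma}

\begin{lemma}[{Fundamental lemma, \cite[Lemma 6.3]{IK}}]\label{sieve}
Let $A_\ell$ be events indexed by some primes $\ell\leqslant z$, and put $A_d=\bigcap_{\ell\mid d}A_\ell$ for their squarefree products $d$. Suppose that $A_d$ has probability $\prod_{\ell\mid d}g(\ell)+O(d/U)$, where $0\leqslant g(\ell)\leqslant\min(C/\ell,1-1/C)$. Let $R$ be the indicator that no $A_\ell$ occurs, and let $\varsigma\geqslant1$. There are $|\lambda_d|\leqslant1$ such that $R^+=\sum_{d\leqslant z^\varsigma}\lambda_d\one_{A_d}\geqslant R$, and both $\E R$ and $\E R^+$ equal
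\[ \big(1+O_C(e^{-\varsigma})\big)\prod_\ell(1-g(\ell))+O(z^{2\varsigma}/U). \]
\end{lemma}

In our applications $A_\ell$ is a congruence condition modulo $\ell$ on the points of a box with all sides $\gg U$. The formula for the probability of $A_d$ then follows from the Chinese remainder theorem.

\section{Reduction steps and the core argument}\label{core}

Fix the data of Theorem~\ref{arith}. Let $r=[K:\Q]$, $G=\Gal(K/\Q)$ and $\OO=\OO_K$. View $K$ inside $\C$, and fix an integral basis. In every ideal class choose an integral ideal $\fc$ coprime to the conductor of $\chi$. Let $D\geqslant1$ be divisible by the discriminant of $K$, by the norm of that conductor and by every $N\fc$, and be such that all $D\eta_j\in\OO$.

Call a nonzero integral ideal $\fa$ \emph{admissible} if it is coprime to $D$ and to $\sigma\fa$ for all $\sigma\ne1$. The admissible primes are the completely split ones not dividing $D$. For admissible $\fa$, put
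\[ \psi(\fa)=\chi(\fa)\,e\Big(\sum_{v\mid\fa}\{E(N\fa)\}_v\Big),\qquad E(m)=\sum_{j=1}^n\frac{\eta_j}{m^j}. \]
Put $\psi(\fa)=0$ for other ideals. Theorem~\ref{arith} asserts cancellation in $\sum\psi(\fp)$.

\subsection{Reduction to sums over boxes}
Let $k\in\{1,4\}$, and fix representatives $\fc_1,\dots,\fc_k$. For $\ba\in\OO^k$, write $\fa_i=\alpha_i\fc_i^{-1}$ and $N(\ba)=\prod N\alpha_i$. If all $\fa_i$ are integral and nonzero, set
\begin{equation}\label{Psi}
\Psi(\ba)=\begin{cases}\psi(\fa_1),&k=1,\\ \psi(\fa_1\fa_2)\overline{\psi(\fa_2\fa_3)}\psi(\fa_3\fa_4)\overline{\psi(\fa_4\fa_1)},&k=4.\end{cases}
\end{equation}
Otherwise set $\Psi(\ba)=0$. Let $R_z(\ba)$ be the indicator that $N(\ba)$ has no prime factor $\ell\leqslant z$ with $\ell\nmid D$.

\begin{proposition}\label{key}
Fix $0<\kappa<1$ and a smooth compactly supported function $\phi$ on $((K\otimes\R)^\times)^k$. There is $c>0$ such that, for every large fixed $s$ and all $H_1,\dots,H_k\in[X^\kappa,X]$,
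\[ \sum_{\ba\in\OO^k}\phi\Big(\frac{\alpha_1}{H_1},\dots,\frac{\alpha_k}{H_k}\Big)R_{X^{1/s}}(\ba)\Psi(\ba)\ll\big(e^{-cs}+o(1)\big)\frac{(H_1\cdots H_k)^r}{(\log X)^k}. \]
\end{proposition}

We abbreviate this weight to $\phi(\ba)$. Call an ideal \emph{$z$-rough} if its norm has no prime factor up to $z$. The case $k=4$ gives the following bilinear estimate.

\begin{lemma}\label{bilinear}
Fix $\epsilon>0$, and let $A,B\in[X^\epsilon,X]$. Let $x_\fa$ and $y_\fb$ be bounded and supported on $X^\epsilon$-rough ideals with norms in $[A,2A]$ and $[B,2B]$, respectively. Then, uniformly,
\[ \sum_{\fa,\fb}x_\fa y_\fb\psi(\fa\fb)=o\big(AB/(\log X)^2\big). \]
\end{lemma}

\begin{proof}
We may fix the classes of $\fa$ and $\fb$. By the unit theorem, $\fa=\alpha\fc_1^{-1}$ and $\fb=\alpha'\fc_2^{-1}$, with $\alpha/A^{1/r}$ and $\alpha'/B^{1/r}$ in a fixed compact subset of $(K\otimes\R)^\times$. Take a smooth compactly supported $\phi_0\geqslant0$ that equals $1$ on this set, and take $z=X^{1/s}$ with $s>1/\epsilon$.

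Form the matrix $(\psi(\fa\fb))$ indexed by all nonzero $\alpha\in\fc_1$ and $\alpha'\in\fc_2$. Weight its rows by $(\phi_0(\alpha/A^{1/r})R_z(\alpha))^{1/2}$, and its columns likewise. The resulting matrix $\mathcal M$ contains the matrix of our bilinear form. The fourth power of its operator norm is at most $\operatorname{tr}(\mathcal M\mathcal M^*\mathcal M\mathcal M^*)$, which is the sum in Proposition~\ref{key} with $k=4$.

The number of $X^\epsilon$-rough ideals of norm at most $2A$ is $O(A/\log X)$, and similarly for $B$. Hence the bilinear form is $\ll(e^{-cs/4}+o(1))AB/(\log X)^2$. Let $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{arith}]
By the prime ideal theorem, it suffices to treat $\sum\psi(\fp)\Omega(N\fp/X)$ for a fixed smooth $\Omega$ of compact support in $(0,\infty)$. For each $\fc$, the unit theorem and a partition of unity give $\phi$ with $\sum_{u\in\OO^\times}\phi(ux)=\Omega(|Nx|/N\fc)$. Apply Proposition~\ref{key} with $k=1$, $\kappa=1/r$ and $H_1=X^{1/r}$, and sum over $\fc$. We get
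\[ \sum_{\fa\ X^{1/s}\text{-rough}}\psi(\fa)\Omega(N\fa/X)\ll\big(e^{-cs}+o(1)\big)X/\log X. \]

Ideals with a repeated prime factor contribute $O_s(X^{1-1/s})$. Up to the same error, the composite ideals contribute
\[ \sum_{2\leqslant j\leqslant s+1}\frac1{j!}\sum_{\fp_1,\dots,\fp_j\ X^{1/s}\text{-rough}}\psi(\fp_1\cdots\fp_j)\,\Omega\big(N(\fp_1\cdots\fp_j)/X\big). \]
Split $\fp_1$ and $\fp_2\cdots\fp_j$ into $O(\log X)$ pairs of dyadic ranges, and separate the variables in $\Omega$ by Mellin inversion. Lemma~\ref{bilinear} with $\epsilon=1/s$ shows that the total is $o(X/\log X)$. So the primes contribute $\ll(e^{-cs}+o(1))X/\log X$, and $s$ is arbitrary.
\end{proof}

\subsection{Lines}\label{lines}
We turn to Proposition~\ref{key}. Put
\[ T=X^{\kappa/2},\qquad U=T^{1/2},\qquad W_i=H_i/T\geqslant T,\qquad y=X^{\kappa_1}, \]
where $0<\kappa_1<\kappa$ is a small constant chosen in Section~\ref{expsums}.

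The point $\ba$ ranges over the box in which the coordinates of $\alpha_i$ are at most $C_0H_i$ in absolute value. Here $C_0$ is large enough that the box contains a neighborhood of the support of $\phi$. The direction $\bw\in\OO^k$ ranges over the box in which the coordinates of $w_i-W_i$ are at most $c_0W_i$ in absolute value. Here $c_0$ is small enough that $|\tau w_i|\asymp W_i$ for all $\tau\in G$.

Let $1\leqslant i\leqslant j\leqslant k$ and $\sigma\in G$, with $\sigma\ne1$ if $i=j$. To these data we attach the form
\begin{equation}\label{forms}
L(\ba,\bw)=\varpi\cdot\big(\alpha_i\,\sigma(w_j)-w_i\,\sigma(\alpha_j)\big)\in\OO_F.
\end{equation}
If $i<j$, we take $F=K$ and $\varpi=1$. If $i=j$, we take $F=K^\sigma$ and a fixed nonzero $\varpi\in\OO$ with $\sigma\varpi=-\varpi$. The value then lies in $F$ because $\sigma^2=1$.

Let $S_F$ be the set of nonzero elements of $\OO_F$ whose largest prime ideal factor has norm in $(y^{1/2},y]$. Define
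\[ g_{\bw}(\ba)=\prod_L\one_{S_F}(L(\ba,\bw)),\qquad\omega(\ba)=\E_{\bw}\,g_{\bw}(\ba), \]
with the product over all the forms \eqref{forms}. Since $L(\bw,\bw)=0$, the function $g_{\bw}$ is constant on each line $\ba+\Z\bw$. Thus $\omega(\ba)$ is the proportion of friable lines among the lines through $\ba$.

For $h\in\Z$, let $\Psi^{(h)}$ be the function \eqref{Psi} formed with $h\eta_1,\dots,h\eta_n$ and the same $D$.

\begin{proposition}\label{cancel}
If $\kappa_1$ is small enough, there is $0<\delta<\kappa/20$ such that
\[ \E_{\ba}\,\phi(\ba)\omega(\ba)\Psi^{(h)}(\ba)\one_{d\mid N(\ba)}\ll X^{-2\delta}\qquad(1\leqslant d,|h|\leqslant X^\delta). \]
\end{proposition}

\begin{proposition}\label{cover}
There is a number $\omega_0$, depending on $X$ and the $H_i$, such that $1\ll\omega_0\leqslant1$ and $\E_{\ba}|\omega(\ba)-\omega_0|^2=o(1)$.
\end{proposition}

\subsection{The core argument}
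Rough points have density zero, so we must first check that they are also evenly covered.

\begin{lemma}\label{roughcover}
For large fixed $s$ and $z=X^{1/s}$,
\[ \E_{\ba}R_z(\ba)|\omega(\ba)-\omega_0|\ll\big(s^{2k}e^{-\delta s/8}+o(1)\big)(\log X)^{-k}. \]
\end{lemma}

\begin{proof}
Let $v_\ell$ be the density of $\ba\bmod\ell$ with $\ell\nmid N(\ba)$, and put
\[ \Xi(\ba)=\prod_{e^s<\ell\leqslant z}v_\ell^{-1}\one_{\ell\nmid N(\ba)}. \]
Mertens' theorem for $K$ gives $R_z\ll(s^2/\log X)^k\,\Xi$, and Lemma~\ref{sieve} gives $\E\,\Xi\ll1$. By Cauchy--Schwarz and Proposition~\ref{cover}, it suffices to prove
\begin{equation}\label{need}
\E_{\ba,\bw,\bw'}(\Xi-1)(g_{\bw}-\omega_0)(g_{\bw'}-\omega_0)\ll e^{-\delta s/4}+o(1).
\end{equation}

Replace $\ba$ by $\ba+t\bw+t'\bw'$ and average over $1\leqslant t,t'\leqslant U$. This costs $O((\log X)^kU/T)$. The second factor does not depend on $t$, and the third does not depend on $t'$. By \eqref{CS}, the fourth power of the new average is at most
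\begin{equation}\label{four}
\E\prod_{i,j\in\{0,1\}}\big(\Xi(\ba+t_i\bw+t_j'\bw')-1\big).
\end{equation}

Expand the product, and consider a term with $J$ factors $\Xi$. Modulo $\ell$, the four points are uniform and pairwise independent unless $t_0\equiv t_1$ or $t_0'\equiv t_1'$. These exceptions have probability $O(1/\ell)$. Since $1-v_\ell\ll1/\ell$, inclusion--exclusion shows that the $J$ points all survive sifting by $\ell$ with probability $v_\ell^J(1+O(\ell^{-2}))$.

Lemma~\ref{sieve} at level $X^\delta$ now evaluates the term as $1+O(e^{-\delta s})+o(1)$. The main terms cancel in \eqref{four}, and \eqref{need} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Let $R^+$ be the majorant of $R_z$ of level $X^\delta$ from Lemma~\ref{sieve}. Then $\E(R^+-R_z)\ll(s^ke^{-\delta s}+o(1))(\log X)^{-k}$. Proposition~\ref{cancel} gives $\E\,\phi\omega R^+\Psi\ll X^{-\delta}$. Finally,
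\[ \omega_0\,\E\,\phi R_z\Psi=\E\,\phi\omega R^+\Psi+O\big(\E(R^+-R_z)+\E R_z|\omega-\omega_0|\big). \]
We conclude by Lemma~\ref{roughcover} and the bound $\omega_0\gg1$.
\end{proof}

\section{Exponential sums along lines}\label{expsums}

In this section we prove Proposition~\ref{cancel}.

\subsection{Regular lines}
The roots of the polynomial $N(\ba+t\bw)$ are $\xi_{i,\tau}=-\tau(\alpha_i/w_i)$, for $i\leqslant k$ and $\tau\in G$. The conjugates of the form \eqref{forms} are
\begin{equation}\label{conj}
\tau L(\ba,\bw)=\tau\big(\varpi w_i\sigma(w_j)\big)\,(\xi_{j,\tau\sigma}-\xi_{i,\tau}).
\end{equation}
Put $\Delta=D\prod_L|N_{F/\Q}L(\ba,\bw)|$. Every unordered pair of roots occurs exactly once in this product.

Call $(\ba,\bw)$ \emph{regular} if:
\begin{enumerate}
\item[(R1)] the $kr$ roots are at mutual distances at least $1$;
\item[(R2)] $\ell^{\ord_\ell\Delta}\leqslant y^{C_1}$ for all $\ell\leqslant y$;
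\item[(R3)] $\ell^2\nmid\Delta N(\bw)$ for all $\ell$ with $y^{1/(2r)}<\ell\leqslant y$.
\end{enumerate}

\begin{lemma}\label{regular}
There is $C_1$, independent of $\kappa_1$, such that for small $\kappa_1$ the proportion of irregular pairs is $O(y^{-1/(2r)})$.
\end{lemma}

\begin{proof}
For fixed $\bw$, failure of (R1) confines $\ba$ to boundedly many slabs of relative width $O(1/T)$.

Up to sign, $\Delta$ is a fixed nonzero integer polynomial in the coordinates of $(\ba,\bw)$. So its zeros modulo $\ell^j$ have density $O(\ell^{-cj})$ for some $c>0$. Take $C_1=2/c$, and take $j$ minimal with $\ell^j>y^{C_1}$. Summing over $\ell\leqslant y$, we see that (R2) fails with probability $O(y^{-1}+y^{C_1+2}/T)$.

In the variables $\tau\alpha_i,\tau w_i$, the polynomial $\Delta N(\bw)$ is a constant times a product of distinct $2\times2$ minors and distinct variables. It is therefore squarefree, so its zeros modulo $\ell^2$ have density $O(\ell^{-2})$. Hence (R3) fails with probability $O(y^{-1/(2r)}+y^3/T)$.
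\end{proof}

For the next two lemmas, fix a regular pair with $\phi(\ba)\ne0$ and $g_{\bw}(\ba)=1$, and let $1\leqslant|h|\leqslant y^{1/(2r)}$. Then $\Delta\leqslant X^{O(1)}$, and all its prime factors are at most $y$. Also $|\xi_{i,\tau}|\asymp T$, so the real conjugates of $\alpha_i+tw_i$ keep their signs for $0\leqslant t\leqslant U$.

\subsection{Reciprocity on a line}

\begin{lemma}\label{factor}
There is a constant $C_2$, independent of $\kappa_1$, such that
\[ \Psi^{(h)}(\ba+t\bw)=F_\chi(t)\prod_{\ell\mid\Delta}F_\ell(t)+O(|h|/T)\qquad(1\leqslant t\leqslant U). \]
All factors are bounded by $1$. The function $F_\chi$ has period $D$, and $F_\ell$ has period $\ell^{C_2\ord_\ell\Delta}$.
\end{lemma}

\begin{proof}
The values of $\chi$ give $F_\chi$, because the signs are constant. For the phase, consider one factor of \eqref{Psi}, involving the set of indices $I$. Put
\[ A(t)=\prod_{i\in I}(\alpha_i+tw_i),\qquad A^*=\prod_{\sigma\ne1}\sigma A,\qquad\fa(t)=A(t)\prod_{i\in I}\fc_i^{-1}. \]
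On our segment, $N\fa(t)$ equals the polynomial $m_I=\pm AA^*/\prod_{i\in I}N\fc_i$ for a fixed choice of sign.

Write $hE(m_I)=Q_I+Q_I^*$, where $Q_I$ is the sum of the principal parts at the zeros of $A$. The resultant of $A$ and $A^*$ divides a bounded power of $\Delta$. Cramer's rule for the Sylvester matrix of $A^n$ and $A^{*n}$ therefore gives a constant $C$ with
\begin{equation}\label{integral}
\Delta^CA^nQ_I\in\OO[t],\qquad\Delta^CA^{*n}Q_I^*\in\OO[t].
\end{equation}

A place $v\nmid\Delta$ cannot divide both $A(t)$ and $A^*(t)$, so it imposes no admissibility condition. By \eqref{integral}, $Q_I^*(t)$ is $v$-integral if $v\mid A(t)$, and $Q_I(t)$ is $v$-integral otherwise. For admissible $\fa(t)$, the reciprocity law \eqref{recip} thus yields
\begin{equation}\label{linerecip}
\sum_{v\mid\fa(t)}\{hE(m_I(t))\}_v\equiv\Tr Q_I(t)-\sum_{v\mid\Delta,\ v\nmid\fa(t)}\{Q_I(t)\}_v+\sum_{v\mid\Delta,\ v\mid\fa(t)}\{Q_I^*(t)\}_v.
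\end{equation}
The leading coefficient of $m_I$ is $\gg T$ in absolute value. Together with (R1) and $|t-\xi_{i,\tau}|\geqslant1$, this gives $\Tr Q_I(t)\ll|h|/T$.

Define $F_\ell(t)=0$ if an integrality or admissibility condition fails above $\ell$. Otherwise let $F_\ell(t)$ be the exponential of the terms with $v\mid\ell$ on the right of \eqref{linerecip}, added over $I$ with the signs from \eqref{Psi}. These conditions, and the set of $v\mid\ell$ that divide $\fa(t)$, depend only on $t$ modulo $\ell^{3\ord_\ell\Delta}$.

In the first sum on the right, $v(A(t))\leqslant2v(D)$. In the second, $v(A^*(t))=0$. So \eqref{integral} gives the stated period.
\end{proof}

\subsection{A prime at which two roots collide}
Choose $\sigma_0\in G$ with $\sigma_0\eta_n\ne\eta_n$. Let $L_0$ be the form \eqref{forms} with $\sigma=\sigma_0$, $i=1$ and $j=j_0$, where $j_0=1$ if $k=1$ and $j_0=2$ if $k=4$. Since $L_0(\ba,\bw)\in S_F$, its norm has a prime factor $\ell_0$ with $y^{1/(2r)}<\ell_0\leqslant y$. By (R3), $\ord_{\ell_0}\Delta=1$ and $\ell_0\nmid N(\bw)$. We may assume $C_2\geqslant2n-1$, and we put $q_0=\ell_0^{C_2}$.

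\begin{lemma}\label{witness}
For every fixed $d\geqslant1$, we have $\|F_{\ell_0}\|_{U^d(\Z/q_0\Z)}^{2^d}\ll\ell_0^{-1/2}$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_0$, which we may assume to be large, and fix $v\mid\ell$. All roots are $v$-integral. By \eqref{conj}, exactly one pair of them is congruent modulo $v$. This pair has the form $\xi=\xi_{1,\tau}$, $\xi'=\xi_{j_0,\tau\sigma_0}$, and $\pi=\xi-\xi'$ has valuation $1$.

If $t$ is not congruent to a root, then $F_\ell(t)=e(-\{R(t)\}_\ell)$, where $R=\sum_I\pm\Tr Q_I\in\Q(t)$. Writing $\mathrm{PP}$ for a principal part, we have
\[ \Tr Q_I=h\sum_{i\in I}\sum_{\sigma\in G}\sum_{j\leqslant n}\sigma(\eta_j)\,\mathrm{PP}_{\xi_{i,\sigma}}(m_I^{-j}). \]
These principal parts have $v$-integral coefficients, except for those at $\xi$ and $\xi'$ with $I=\{1,j_0\}$.

For this $I$, write $m_I=(t-\xi)(t-\xi')u(t)$, where $u$ is $v$-integral and $u(\xi)$ is a unit. Expand
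\[ m_I^{-j}=(t-\xi)^{-j}\pi^{-j}\Big(1+\frac{t-\xi}\pi\Big)^{-j}u(t)^{-j}. \]
The coefficient of $(t-\xi)^{l-j}$ has valuation at least $-j-l$. Within the principal parts, the valuation $1-2n$ is reached only for $j=n$ and $l=n-1$. The expansion at $\xi'$ is the same with $-\pi$ in place of $\pi$. Therefore
\[ \pi^{2n-1}R(t)\equiv h\,\tau(\eta_n-\sigma_0\eta_n)\binom{-n}{n-1}\frac{u(\xi)^{-n}}{t-\xi}\pmod v. \]
So $R_1=\ell^{2n-1}R$ is a $v$-integral combination of negative powers of the $t-\xi_{i,\sigma}$, and it reduces to $c/(t-\xi)$ with $c\neq0$. The reduction is defined over $\mathbb F_\ell$, because $R_1\in\Q(t)$.

Expand the Gowers norm, with shifts $x=(x_1,\dots,x_d)$. For all but a proportion $O(1/\ell)$ of the shifts, the $2^d$ numbers $\epsilon\cdot x$ are distinct modulo $\ell$. In that case
\[ R_2(t)=\sum_{\epsilon\in\{0,1\}^d}(-1)^{|\epsilon|}R_1(t+\epsilon\cdot x) \]
reduces to a rational function with exactly $2^d$ poles, all simple. After discarding $O(1)$ classes modulo $\ell$, we must bound the average of $e(-R_2(t)/\ell^{2n-1})$.

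If $n=1$, Weil's bound gives $O(\ell^{-1/2})$. If $n\geqslant2$, sum first over each coset of $\ell^{2n-2}\Z$. This sum vanishes unless $R_2'(t)\equiv0\bmod\ell$, which happens on only $O(1)$ classes. The average is then $O(1/\ell)$.
\end{proof}

\subsection{Proof of Proposition~\ref{cancel}}
Replace $\ba$ by $\ba+t\bw$ and average over $1\leqslant t\leqslant U$. The function $g_{\bw}$ is unchanged, and $\phi$ changes by $O(U/T)$. By Lemmas~\ref{regular} and~\ref{factor}, it is enough to save a fixed power of $X$ in
\begin{equation}\label{linesum}
\E_{t\leqslant U}\,\one_{d\mid N(\ba+t\bw)}F_\chi(t)\prod_{\ell\mid\Delta}F_\ell(t)
\end{equation}
for the pairs considered above and for $d,|h|\leqslant y^{1/(2r)}$.

Choose $\kappa_1$ so small that Lemma~\ref{regular} holds and $y^{(C_1+1)C_2}\leqslant U^{1/4}$. By (R2), every $F_\ell$ has period at most $U^{1/4}$. The product of these periods is $X^{O(1)}$. We can therefore group all the factors in \eqref{linesum} other than $F_{\ell_0}$ into a bounded number $J$ of functions, whose periods $q_1,\dots,q_J\leqslant U^{1/2}$ are coprime to $\ell_0$.

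Replace $t$ by $t+q_1x_1+\dots+q_Jx_J$ and average over $1\leqslant x_m\leqslant q_0$. This costs $O(U^{-1/4})$. The $m$th function does not depend on $x_m$, so \eqref{CS} bounds the average over the $x_m$ by $\|F_{\ell_0}\|_{U^J(\Z/q_0\Z)}$. Lemma~\ref{witness} now gives the required saving, and we take $\delta$ small enough.\qed

\section{Friable lines}\label{friable}

In this section we prove Proposition~\ref{cover}. Fix a form $L$ with data $i,j,\sigma,F$, and let $r_F=[F:\Q]$. The coordinates of $L(\ba,\bw)$ are $O(M)$, where
\[ M=H_iH_j/T=TW_iW_j. \]
The number $u=r_F\log M/\log y$ stays in a compact subset of $[1,\infty)$. Hence $\omega_L=\rho(u)-\rho(2u)\gg1$. We shall take $\omega_0=\prod_L\omega_L$.

For a large constant $C$, let $f$ be the restriction of $\one_{S_F}-\omega_L$ to $[-CM,CM]^{r_F}$. Extend it by zero to $Z=\OO_F/M'\OO_F$, where $M'=\lceil10CM\rceil$.

\subsection{Uniformity of friable elements}

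\begin{lemma}\label{uniform}
For every fixed $d\geqslant2$, we have $\|f\|_{U^d(Z)}=o(1)$.
\end{lemma}

\begin{proof}
Let $\chi_y$ be the indicator of the nonzero elements of $\OO_F$ having no prime ideal factor of norm above $y$. It is multiplicative, and $\one_{S_F}=\chi_y-\chi_{\sqrt y}$. We treat $\chi_y-\rho(u)$; the other term is identical.

We first check that $\chi_y-\rho(u)$ sums to $o(M^{r_F})$ over any residue class to a fixed modulus in any box within $[-CM,CM]^{r_F}$. Apply inclusion--exclusion over the squarefree ideals $\fd$ composed of primes of norm above $y$. Each element has $O(1)$ such divisors. Fix a small $\epsilon>0$.

The lattice $\fd$ has a basis of size $O(N\fd^{1/r_F})$, so we can count its points asymptotically when $N\fd\leqslant M^{r_F(1-\epsilon)}$. By the prime ideal theorem, these $\fd$ contribute the density
\[ \sum_{m\geqslant0}\frac{(-1)^m}{m!}\int_{\substack{t_1,\dots,t_m\geqslant1\\ t_1+\dots+t_m\leqslant(1-\epsilon)u}}\frac{\mathrm dt_1\cdots\mathrm dt_m}{t_1\cdots t_m}+o(1)=\rho((1-\epsilon)u)+o(1). \]
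An ideal of norm $O(M^{r_F})$ with a larger divisor $\fd$ has a cofactor $\mathfrak m$ of norm $O(M^{r_F\epsilon})$. The number of such ideals is
\[ \ll\sum_{\mathfrak m}\frac{M^{r_F}}{N\mathfrak m\,\log y}\ll\epsilon M^{r_F}. \]
Those of norm at least $\epsilon M^{r_F}$ have $O(\log^{r_F}(1/\epsilon))$ generators in the box. The proportion of elements of smaller norm tends to zero with $\epsilon$. Letting $\epsilon\to0$ proves the claim.

By the triangle inequality and sign changes in the basis, we may work in the positive orthant. Let $f_0$ be the restriction of $\chi_y-\rho(u)$ to $[1,CM]^{r_F}$. No cube wraps around, so we may compute its Gowers norm in the group of Proposition~\ref{sun}, at the cost of a bounded factor. Apply that proposition to $\chi_y$ and to the constant $1$. We get $f_0=f_{\mathrm s}+f_{\mathrm u}$ with $\|f_{\mathrm u}\|_{U^d}\leqslant2\epsilon$.

Let $\Pi$ be the average over translations by $Qx$ with $x\in[1,\epsilon M/R]^{r_F}$. Then $f_{\mathrm s}-\Pi f_{\mathrm s}=O(\epsilon)$ pointwise. The claim gives $\Pi f_0=o(1)$ pointwise. Since $\Pi$ does not increase Gowers norms, the identity
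\[ f_0=\Pi f_0+(f_{\mathrm s}-\Pi f_{\mathrm s})+(f_{\mathrm u}-\Pi f_{\mathrm u}) \]
gives $\|f_0\|_{U^d}\ll\epsilon+o(1)$.
\end{proof}

\subsection{Uniformity along random directions}
Call a fixed integer polynomial map $\varphi:\OO^k\times\OO^k\to\OO_F$ \emph{spanning} if it has two properties. Its values span $F$ over $\Q$. Each monomial of $\varphi(\bw,\bw')$ is a coordinate of $w_i$ or $w_i'$ times a coordinate of $w_j$ or $w_j'$.

\begin{lemma}\label{directions}
Fix spanning maps $\varphi_1,\dots,\varphi_d$ and $0<\epsilon<1$. Put $Q_m(\bw,\bw')=\{t\varphi_m(\bw,\bw'):|t|\leqslant\epsilon T\}$. Then $\E_{\bw,\bw'}\|f\|_{Q_1,\dots,Q_d}=o(1)$.
\end{lemma}

\begin{proof}
Identify the dual of $Z$ with $(\frac1{M'}\Z/\Z)^{r_F}$. For $\zeta$ in this group and fixed $\epsilon'>0$, set
\[ \Lambda_m(\zeta)=\E_{\bw,\bw'}\big|\E_{|t|\leqslant\epsilon'T}\,e\big(t\,\zeta\cdot\varphi_m(\bw,\bw')\big)\big|^2. \]
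We claim that, with $C_3$ independent of $\epsilon'$,
\begin{equation}\label{spectrum}
|\{\zeta:\Lambda_m(\zeta)\geqslant\lambda\}|\ll_{\epsilon'}\lambda^{-C_3}\qquad(0<\lambda<1).
\end{equation}
Open the square and apply Lemma~\ref{weyl}. If its first alternative holds, then $\lambda^{-1}\gg_{\epsilon'}X^c$, and \eqref{spectrum} is trivial because $|Z|\leqslant X^{O(1)}$.

Otherwise there is $q\ll_{\epsilon'}\lambda^{-O(1)}$ with $\|q\vartheta\|\ll_{\epsilon'}\lambda^{-O(1)}/M$ for every coefficient $\vartheta$ of $\zeta\cdot\varphi_m$. These coefficients are fixed integer linear forms in $\zeta$, of full rank because $\varphi_m$ is spanning. So each coordinate of $\zeta$ satisfies a bound of the same kind. As $M'\asymp M$, this proves \eqref{spectrum}.

Suppose that the lemma fails along a sequence of $X$. Fix a power of two $J>C_3$, and iterate Proposition~\ref{concat} $\log_2J$ times. We obtain constants $\epsilon'$ and $d'$ such that
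\begin{equation}\label{large}
\E\|f\|_{Q_1',\dots,Q'_{d'}}\gg1.
\end{equation}
The average is over $J$ independent pairs $(\bw_l,\bw_l')$, and each $Q'$ has the form
\[ Q'=\Big\{\sum_{l\leqslant J}t_l\varphi_{m_l}(\bw_l,\bw_l'):|t_l|\leqslant\epsilon'T\Big\}. \]

Let $\mu_{Q'}$ be the density of $Q'-Q'$ with respect to the uniform probability on $Z$. Parseval's identity, independence and \eqref{spectrum} give
\[ \E\|\mu_{Q'}\|_2^2\leqslant\sum_\zeta\prod_{l\leqslant J}\Lambda_{m_l}(\zeta)\ll1. \]
On the other hand, Cauchy--Schwarz in the shifts gives
\[ \|f\|_{Q_1',\dots,Q'_{d'}}^{2^{d'}}\leqslant\|f\|_{U^{d'+1}(Z)}^{2^{d'}}\prod_{m\leqslant d'}\|\mu_{Q'_m}\|_2. \]
By Markov's inequality and Lemma~\ref{uniform}, the left side tends to zero in probability. It is at most $1$, so this contradicts \eqref{large}.
\end{proof}

\subsection{Proof of Proposition~\ref{cover}}
The variance is $\E(g_{\bw}-\omega_0)(g_{\bw'}-\omega_0)$. Telescope the first factor. It then suffices to prove, for each $L$ and each set $\mathcal L$ of other forms, that
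\begin{equation}\label{telescope}
\E_{\ba,\bw,\bw'}\,f(L(\ba,\bw))\,\big(g_{\bw'}(\ba)-\omega_0\big)\prod_{L'\in\mathcal L}\one_{S_{F'}}(L'(\ba,\bw))=o(1).
\end{equation}

\emph{Step 1: directions that preserve the other factors.} With $x_i=\alpha_i/w_i$, we have $L=\varpi w_i\sigma(w_j)\,l(x)$, where $l(x)=x_i-\sigma x_j$. Over $\C$, the equation $l(x)=0$ identifies the coordinates $\tau x_i$ and $\tau\sigma x_j$. Because $\sigma^2=1$, these pairs of coordinates are disjoint from each other. Different forms have no pair in common. Hence the kernel of one such map is never contained in the kernel of another.

For each $L'\in\mathcal L$ we may therefore fix $x\in\OO^k$ with $l'(x)=0\ne l(x)$. Translating $\ba$ by $(w_1x_1,\dots,w_kx_k)$ preserves $L'$ and adds $\varpi l(x)w_i\sigma(w_j)$ to $L$. This map is spanning; when $i=j$, note that the squares of $F$ span $F$.

Translating $\ba$ by $\bw'$ preserves $g_{\bw'}$ and adds $L(\bw',\bw)$ to $L$. This map is also spanning. Denote all these maps by $\varphi_1,\dots,\varphi_d$.

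\emph{Step 2: the values of $L$ are well spread.} Let $\fd=(w_i,\sigma w_j)$. The nonzero elements of an ideal $\fb$ have size $\gg N\fb^{1/r}$. So $w_i\in\fb$ has probability $O(1/N\fb)$, uniformly in $\fb$.

If $i<j$, it follows that $N\fd>B$ with probability $\ll\sum_{N\fb>B}N\fb^{-2}$. If $i=j$, then $\fd$ is $\sigma$-stable, so up to boundedly many ramified factors it is extended from $F$. The sum of $1/N\fb$ over such ideals converges. In both cases, the probability that $N\fd>B$ tends to zero as $B\to\infty$, uniformly in $X$.

Suppose that $N\fd\leqslant B$, and let $\ba$ be the difference of two points of the box with the same value of $L$. Then $x=\alpha_i/w_i=\sigma(\alpha_j/w_j)$ lies in $F\cap\fd^{-1}$ and has size $O(T)$. This leaves $O_B(T^{r_F})$ choices for $\alpha_i$ and $\alpha_j$, out of a total of $\asymp(H_iH_j)^{r_F}$. So $L(\cdot,\bw)$ takes each value with probability $O_B(M^{-r_F})$.

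\emph{Step 3: conclusion.} In \eqref{telescope}, translate $\ba$ by integer multiples $|t_m|\leqslant\epsilon T$ of the directions from Step~1, and average over the $t_m$. This costs $O(\epsilon)$. Apply \eqref{CS} in $t_1,\dots,t_d$ to remove every factor except $f$. What remains is a nonnegative function of $L(\ba,\bw)$, so by Step~2 we may replace its average over $\ba$ by an average over $Z$.

The left side of \eqref{telescope} is thus
\[ \ll\epsilon+\mathbb P(N\fd>B)+O_B\big(\E_{\bw,\bw'}\|f\|_{Q_1,\dots,Q_d}\big). \]
The last term is $o(1)$ by Lemma~\ref{directions}. Letting $\epsilon\to0$ and $B\to\infty$ proves Proposition~\ref{cover}, and with it Theorem~\ref{arith}.\qed

\section{Convergence in law}\label{law}

We use the following standard principle. Random elements of a separable Banach space converge in law if their truncations at each level $H$ do, and if the truncation errors tend to zero in probability as $X\to\infty$ and then $H\to\infty$.

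\subsection{The limit random variable}
We prove Proposition~\ref{series}. Condition on $\Phi$, and consider the terms with $H<|h|\leqslant H'\leqslant2H$. Those with $d_h=d$ have total size $O((H|d|)^{-1/2})$, and they occur only for $|d|\ll H$. For $d\ne1$ these groups are independent and centered, and the squares of their bounds add up to $O(H^{-1}\log H)$.

By Hoeffding's inequality, the block is $O(H^{-1/3})$ at a given $t$, except with probability $O(\exp(-H^{1/4}))$. Its derivative in $t$ is $O(H)$. So a union bound over $H'$ and over $H^2$ equally spaced values of $t$ makes the estimate uniform. The Borel--Cantelli lemma along dyadic $H$ finishes the proof.\qed

\subsection{Proof of Theorem~\ref{main}}
Fix $H$, and restrict to $|h|\leqslant H$ with $h\ne a$; the sum with $h=a$ vanishes. Let $K_0$ be generated by $i$ and the $\sqrt{d_h}$. Let $K_1$ be a finite Galois extension of $\Q$ containing $K_0$ and the $\sqrt{\nu_h}$.

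Given $p$, choose a prime $\mathfrak P\mid p$ of $K_1$ uniformly at random. By Chebotarev's theorem, its Frobenius element converges in law to $\Phi|_{K_1}$. If that element fixes $\sqrt d$, then $\mathfrak P$ embeds $\sqrt d$ in $\Q_p$, and we let $\theta_d(\mathfrak P)$ be the fractional part of $2\sqrt d/p^n$. For large $p$, Lemma~\ref{salie} says that $\Kl_{p^n}(a-h,b)$ is given by \eqref{Vh} with this Frobenius element and these angles. Note that $\theta_1(\mathfrak P)=2/p^n\to0$.

Fix $\Phi_0\in\Gal(K_0/\Q)$, and let $K$ be its fixed field. The primes with Frobenius $\Phi_0$ split completely in $K$, and $\fp=\mathfrak P\cap K$ is uniform among the primes above $p$. Let $K'$ be generated over $K_0$ by those $\sqrt{\nu_h}$ with $\nu_h\in K$. The extension $K'/K$ is abelian. The Artin symbol of $\fp$ in it detects whether the Frobenius is $\Phi_0$, and it determines all the signs in \eqref{Vh}.

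Apply Theorem~\ref{arith} with $\chi$ a character of $\Gal(K'/K)$, with $\eta_1=\dots=\eta_{n-1}=0$, and with
\[ \eta_n=2\sum_{d\ne1,\ \sqrt d\in K}k_d\sqrt d. \]
This number is irrational unless all the integers $k_d$ vanish. By Weyl's criterion, the angles $\theta_d(\mathfrak P)$ with $d\ne1$ are jointly equidistributed, independently of the Artin symbol. (If $K=\Q$, there are no such angles.) This proves the first assertion.

For the second, the path lies within $O(p^{-n/2})$ of the step function
\[ S(t)=p^{-n/2}\sum_{x\leqslant tp^n,\ p\nmid x}e\big((ax+b\bar x)/p^n\big). \]
Computing the Fourier coefficients of $S(t)-tS(1)$ gives, in $L^2$,
\[ S(t)-\int_0^1S=\Big(t-\frac12\Big)\Kl_{p^n}(a,b)+\sum_{h\ne0}\frac{e(ht)}{2\pi ih}\Kl_{p^n}(a-h,b). \]
The Kloosterman sums are bounded by $2$. For $\gamma\geqslant2$, the Hausdorff--Young inequality therefore bounds the terms with $|h|>H$ by $O_\gamma(H^{-1/\gamma})$ in $L^\gamma$. The same bound holds for $\mathrm K$. So the second assertion follows from the first.\qed

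\subsection{Rearranged paths}
Uniform control of the tails will come from the following Diophantine lemma.

\begin{lemma}\label{dioph}
Let $K$ be quadratic and $\eta\in K\setminus\Q$. Consider the split primes $\fp$ for which
\[ \|m\{\eta/p\}_\fp\|<\epsilon/m^2\quad\text{for some }1\leqslant m\leqslant p^{1/3}. \]
Their upper density tends to zero as $\epsilon\to0$.
\end{lemma}

\begin{proof}
It suffices to count such primes with $X\leqslant p\leqslant2X$. The inequality implies $m\eta\equiv u\bmod\fp$ for an integer $|u|\leqslant2X/m^2$. Then $p$ divides $N(Du-Dm\eta)$, a nonzero integer of size $O(X^2)$. So each $m$ accounts for $O(X/m^2)$ primes, and all $m>(\log X)^2$ together account for $O(X/(\log X)^2)$.

For smaller $m$, fix an ideal class and use \S\ref{lines} with $k=n=1$, $\eta_1=\eta$, $\chi=1$ and $H_1=X^{1/r}$. Choose $\phi\geqslant0$ so that each of our primes equals $\alpha\fc^{-1}$ for some $\alpha$ with $\phi(\alpha)=1$. By Lemma~\ref{roughcover}, we have $\omega(\alpha)\geqslant\omega_0/2$ for all but $O((s^2e^{-\delta s/8}+o(1))X/\log X)$ of them.

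A multiple of a Fej\'er kernel gives a nonnegative polynomial $\sum_{|h|\leqslant m^2/\epsilon}c_{m,h}e(hx)$, with $c_{m,h}\ll\epsilon/m^2$, that is at least $1$ when $\|x\|<\epsilon/m^2$. The number of remaining primes is therefore
\[ \ll\sum_{m\leqslant(\log X)^2}\sum_hc_{m,h}\sum_\alpha\phi(\alpha)\omega(\alpha)R^+(\alpha)\Psi^{(hm)}(\alpha). \]
The terms with $h=0$ give $O(\epsilon sX/\log X)$ by Lemma~\ref{sieve}. The others give $O(X^{1-\delta/2})$ by Proposition~\ref{cancel}. Take first $s$ large and then $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rearranged}]
Each step of the rearranged path has size at most $p^{1-n/2}$. So the path lies within $O(p^{1-n/2})$ of the partial sum over $x\leqslant tp^{n-1}$. Insert the Fourier series of $\one_{[0,t]}$, truncated at $p^{n-1}$. Uniformly in $t$, this gives
\begin{equation}\label{completion}
\Kl^\circ_{p^n}(t;(a,b))=\sum_{|h|\leqslant p^{n-1}}\beta(h;t)\Kl_{p^n}(a-ph,b)+O(p^{1-n/2}\log p).
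\end{equation}

Let $K=\Q(\sqrt{ab})$, and choose $\fp\mid p$ at random. Lemma~\ref{salie} and the binomial series give
\[ \Kl_{p^n}(a-ph,b)=2\operatorname{Re}\Big(\zeta_\fp\,e\Big(\sum_{j<n}\vartheta_j(\fp)h^j\Big)\Big),\qquad\vartheta_j(\fp)=\Big\{\binom{1/2}j\frac{2\sqrt{ab}}{(-a)^jp^{n-j}}\Big\}_\fp. \]
Here $\zeta_\fp$ is a fourth root of unity that depends only on the class of $\fp$ in a fixed ray class group. By Theorem~\ref{arith}, used with each exponent up to $n$, the vector $(\vartheta_j(\fp))_{j<n}$ is equidistributed in $(\R/\Z)^n$ within every such class. We may thus absorb $\zeta_\fp$ into $\vartheta_0$. Hence every truncation of \eqref{completion} converges in law to the corresponding truncation of $\mathrm K_n^\circ$.

It remains to bound the tails. Suppose that
\begin{equation}\label{bad}
\|m\vartheta_{n-1}(\fp)\|\geqslant\epsilon/m^2\qquad(1\leqslant m\leqslant p^{1/3}).
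\end{equation}
Fix a small $\delta_0=\delta_0(n)>0$, and let $H\leqslant p^{n-1}$. If the sum of $e(\sum_j\vartheta_j(\fp)h^j+th)$ over an interval in $[-2H,2H]$ exceeds $H^{1-\delta_0}$ in modulus, then Lemma~\ref{weyl} gives
\[ m\ll H^{C\delta_0},\qquad\|m\vartheta_{n-1}(\fp)\|\ll H^{C\delta_0-2}, \]
since $n-1\geqslant2$. This contradicts \eqref{bad} once $H$ is large in terms of $\epsilon$. By partial summation on dyadic blocks, the terms with $|h|>H$ in \eqref{completion} are then $O_\epsilon(H^{-\delta_0})$, uniformly in $t$.

By Lemma~\ref{dioph}, the condition \eqref{bad} holds outside a set of primes whose upper density tends to zero with $\epsilon$. A uniform $\vartheta_{n-1}$ satisfies the same inequality for all $m$ with probability $1-O(\epsilon)$. So the series $\mathrm K_n^\circ$ converges uniformly almost surely, and the first assertion follows.

Finally, any $n$ values of the random polynomial at distinct integers are independent and uniform, since the Vandermonde matrix is nonsingular. Thus the truncations of $\mathrm K_n^\circ$ and $\Kl^\circ$ at $H$ have the same law when $n>2H$. Their tails at a fixed $t$ have variance $O(1/H)$, so the finite distributions converge. For $n\geqslant4$, independence of any four coefficients gives
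\[ \E|\mathrm K_n^\circ(t)-\mathrm K_n^\circ(t')|^4\ll\Big(\sum_h|\beta(h;t)-\beta(h;t')|^2\Big)^2=|t-t'|^2, \]
uniformly in $n$. Kolmogorov's criterion yields tightness, and the proof is complete.
\end{proof}

\end{document}
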